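\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\sX}{\mathscr X}
\newcommand{\wt}[1]{\langle #1\rangle}

\begin{document}

\title[The multidimensional Riemann problem]{The Riemann problem for multidimensional hyperbolic systems with multiple speeds: Shocks, rarefactions, and sonic fronts issuing from a curved discontinuity}
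\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve, locally in time, the Cauchy problem for symmetrizable quasilinear hyperbolic systems in any dimension with smooth data that jump across a curved hypersurface. We assume that the one-dimensional Riemann problems along the hypersurface are solved by a fixed, nonresonant pattern of rarefactions and uniformly stable shocks. The pattern may contain any number of waves, in any families and of any size. No compatibility conditions are imposed on the derivatives of the data. The solution is piecewise $C^\infty$ in coordinates that open up the initial edge, and it is unique in this class. Nonresonance holds for all weak waves, and for the isentropic Euler equations at all amplitudes.

Our approach shares a feature with Speck's work on shock formation with multiple speeds: derivatives adapted to one characteristic family can be commuted through the equations of the other families, provided that these are written in first-order form and weighted by the inverse foliation density. We treat all families at once, using a single coordinate that is adapted to each family along its own wave.
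\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In one space dimension, a jump in the data of a hyperbolic system splits into a sequence of waves, one for each characteristic speed \cite{Lax}. Our goal is to prove the corresponding statement in several dimensions, when the jump is carried by a curved hypersurface and the data on its two sides are smooth. The wave fronts are then free boundaries. They all issue from the same edge, and they exchange signals on arbitrarily short time scales. We first give a rough version of the result; see Theorem~\ref{T:MAIN} for the precise one.

\begin{theorem}[\textbf{Main theorem} (rough statement)]
Consider a symmetrizable hyperbolic system in $d\ge2$ space dimensions, with data that are smooth on each side of a hypersurface $\Gamma$. Suppose that the normal Riemann problems along $\Gamma$ are solved by one nonresonant pattern of rarefactions and uniformly stable shocks. Then for a short time there is a unique piecewise smooth solution with this pattern. Each family that is absent from the pattern contributes a characteristic front, across which the solution is continuous but its derivatives may jump.
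\end{theorem}

\begin{remark}[\textbf{What the theorem does not cover}]
We do not treat contact discontinuities with a nonzero jump, weakly stable shocks, or points of $\Gamma$ at which a wave changes type. Some restriction of the first kind is needed for smooth data, since vortex sheets in three-dimensional gas dynamics are violently unstable. Our estimates lose derivatives, and we work with $C^\infty$ data.
\end{remark}

\subsection{Context and prior results}
The one-dimensional problem with piecewise smooth data is treated by Li--Yu \cite{LiYu}. In several dimensions, Harabetian \cite{Ha} constructed general wave patterns for \emph{analytic} data.

For smooth data, the theory began with Majda's construction of a single shock front \cite{Ma1,Ma2}. His book \cite{Ma3} raised the corresponding problem for rarefactions. Alinhac \cite{Al} constructed a single rarefaction for general systems, and M\'etivier \cite{Me2} constructed fronts that carry a jump in the gradient. Patterns of two waves were obtained by M\'etivier \cite{Me1}, Bui--Li \cite{BL}, and Li \cite{Li}. In these constructions, families that do not carry one of the chosen waves must be suppressed by compatibility conditions on the derivatives of the data.

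Much more is known for gas dynamics. Chen--Li \cite{CL} studied general piecewise smooth data for the two-dimensional Euler equations, including the vortex sheets of Coulombel--Secchi \cite{CS}. Luo--Yu \cite{LY} used the acoustical geometry of Christodoulou \cite{Ch} to obtain estimates for rarefactions without loss of derivatives. Recent work of He--He \cite{HH} and Jia--Luo \cite{JL1,JL2} addresses further estimates for rarefactions, mixed configurations, and vacuum states. These papers use the particular structure of the Euler equations.

To our knowledge, Theorem~\ref{T:MAIN} is the first result for smooth data that allows a general system, an arbitrary number of shocks and rarefactions, and arbitrary derivatives on the two sides of $\Gamma$. For the Euler equations, it overlaps with the works just cited and does not contain them.

\subsection{The systems and data under study}
Let $x=(x^1,y)\in\R\times\T^{d-1}$. The index $a$ runs over $2,\dots,d$, and repeated indices $a$ are summed. We study
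\begin{equation}\label{E:SYS}
\p_tU+M^1(U)\p_1U+M^a(U)\p_aU=0,
\end{equation}
where $U$ takes values in an open set $\mathcal O\subset\R^n$. We assume that there is a smooth symmetric matrix $A(U)>0$ such that every $AM^i$ is symmetric.

Set $M(U,\eta):=M^1+\eta_aM^a$. We work in an open set of $(U,\eta)$ on which the distinct eigenvalues $\lambda_1<\dots<\lambda_m$ of $M$ have constant multiplicities $m_j$. We assume that on this set there are smooth $n\times m_j$ matrices $R_j$ with
\[
MR_j=\lambda_jR_j,\qquad R^\top AR=I,\qquad R:=(R_1,\dots,R_m).
\]
We put $\ell_j:=R_j^\top A$ and $\Pi_j:=R_j\ell_j$. The symbols $dM$ and $d\lambda_j$ denote derivatives with respect to $U$. A jump $[f]$ is the right trace minus the left trace.

Let $\Gamma=\{x^1=g(y)\}$, with $g$ smooth. The data are $\mathring U^\pm$ on $\pm(x^1-g(y))>0$. Here $\mathring U^\pm$ are smooth on $\R\times\T^{d-1}$, have bounded derivatives, and take values in a compact subset of $\mathcal O$. We denote by $U^\pm$ the smooth local solutions with data $\mathring U^\pm$. In the following assumptions, $\eta=-\nabla g(y)$.

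\medskip\noindent\textbf{(H1) The wave pattern.} There are states $U_0(y),\dots,U_m(y)$ and speeds
\[
\xi_1^-\le\xi_1^+<\xi_2^-\le\xi_2^+<\dots<\xi_m^-\le\xi_m^+,
\]
all smooth in $y$, such that $U_0$ and $U_m$ are the traces of $\mathring U^-$ and $\mathring U^+$ on $\Gamma$. The $j$-th wave has one of the following types, independently of $y$.
\begin{itemize}
\item[(R)] \emph{Rarefaction.} We have $m_j=1$ and $\xi_j^-<\xi_j^+$. A smooth curve $\bar U(\xi,y)$, $\xi_j^-\le\xi\le\xi_j^+$, joins $U_{j-1}$ to $U_j$, with $\lambda_j(\bar U)=\xi$ and $\bar U':=\p_\xi\bar U$ parallel to $R_j$.
\item[(S)] \emph{Shock.} We have $m_j=1$, $\xi_j^\pm=s_j$, and $\lambda_j(U_j)<s_j<\lambda_j(U_{j-1})$. The system is conservative, $M^i=dF^i$, and $s_j[U]=[F^1+\eta_aF^a]$.
\item[(N)] \emph{No jump.} We have $U_{j-1}=U_j$ and $\xi_j^\pm=\lambda_j(U_j)$.
\end{itemize}
We extend $\bar U$ by $U_j$ between the waves. It follows from (H1) that
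\begin{equation}\label{E:SIGN}
\xi-\lambda_j(\bar U)<0\ \text{ to the left of wave }j,\qquad \xi-\lambda_j(\bar U)>0\ \text{ to its right}.
\end{equation}
The one-sided limits of this quantity are also nonzero, except at the edges of wave $j$ when that wave has type R or N.

\medskip\noindent\textbf{(H2) Stability of the shocks.} Near the states adjacent to a shock, the eigenvalues of $\sum_i\zeta_iM^i$ have constant multiplicities for $\zeta\ne0$. For each $y$, the planar shock is uniformly stable in the sense of Majda \cite{Ma1}; that is, its linearization satisfies the uniform Kreiss--Lopatinski condition. This assumption is void when there are no shocks.

\medskip\noindent\textbf{(H3) Nonresonance.} For every $y$ and every integer $k\ge1$, the following problem has only the zero solution. The unknowns are one number $\psi_j$ for each shock, and a piecewise smooth function $V(\xi)$ that vanishes for $\xi<\xi_1^-$ and for $\xi>\xi_m^+$:
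\begin{equation}\label{E:RES}
\begin{aligned}
\cL_kV:=kV+(M(\bar U)-\xi)V'+dM(\bar U)[V]\,\bar U'&=0&&\text{away from the points }\xi_j^\pm,\\
(M(\bar U)-\xi)[V]&=0&&\text{at }\xi_j^\pm\text{, types R and N},\\
(k+1)\psi_j[\bar U]-[(M(\bar U)-\xi)V]&=0&&\text{at }s_j\text{, type S}.
\end{aligned}
\end{equation}

Thus, (H3) excludes one-dimensional modes $t^kV(x/t)$. Solvability conditions of this kind already occur in one dimension \cite{LiYu}. We verify (H3) for weak waves and for the isentropic Euler equations in Subsect.~\ref{SS:EX}. Note that (H1)--(H3) involve only the traces of the data and the normal to $\Gamma$.

\subsection{Overview of the proof}
Speck \cite{Sp} proved shock formation for two coupled waves with different speeds. He observed that vectorfields adapted to the characteristics of one wave can be commuted through the equation of the other, once that equation is written as a first-order system and multiplied by the inverse foliation density $\mu$. He then recovered the transversal derivative of the second wave algebraically from the system.

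In the Riemann problem, $\mu\approx t$ vanishes at the initial time, and \emph{every} family needs an adapted foliation. We use one coordinate $u$ that is an eikonal function for the $j$-th family along the $j$-th wave, whenever that wave has type R or N. After weighting by $\mu$ and changing the frame, the coefficient of $\p_u$ becomes a fixed diagonal matrix $\Omega(u)$; see \eqref{E:NORMAL}. Tangential derivatives commute exactly with $\Omega(u)\p_u$. Along each wave, the transversal derivatives of the other families are recovered algebraically, as in \cite{Sp}.

The sign of the energy flux in \cite{Sp} is available only for the fastest family. We do without it by first constructing a solution up to an error $O(t^\infty)$, and then using a weight $t^{-\gamma}$ with $\gamma$ large. In the variable $\log t$, the fronts stay a fixed distance apart, and the parameter $\gamma$ decouples them.

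We borrow several tools. The good unknown, and the combination of a formal solution with singular weights and a Nash--Moser scheme, come from Alinhac \cite{Al}. So does the use of norms in which a normal derivative counts twice. The $L^2$ theory of a single shock is due to Majda and M\'etivier, and we quote it in Theorem~\ref{T:MM}. The iteration with an approximate inverse follows Zehnder \cite{Ze}.

\subsection{Paper outline}
Sect.~\ref{S:GEO} sets up the coordinates and equations. Sect.~\ref{S:APP} constructs the approximate solution, and Sect.~\ref{S:NORMS} introduces the norms. Sect.~\ref{S:LIN} contains the linear estimates, from which we build a Newton correction in Sect.~\ref{S:NEWTON}. Sect.~\ref{S:MAIN} contains the main theorem and its applications.

\section{The geometric setup}\label{S:GEO}

\subsection{Sectors and configurations}
Fix constants $\xi_L<\min\xi_1^-$ and $\xi_R>\max\xi_m^+$. In the interior of an interval $[u_L,u_R]$, choose disjoint closed sets $I_1<\dots<I_m$, where $I_j$ is an interval for type R and a point otherwise.

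These sets divide $[u_L,u_R]$ into closed \emph{sectors}. The sectors are the \emph{fans} $I_j$ of type R and the $m+1$ remaining \emph{gaps}. A common endpoint of two sectors is an \emph{interface}. It is \emph{sonic} if it belongs to a wave of type R or N.

Let $\chi^0(u,y)$ be continuous in $u$ and affine on each sector, with values $\xi_L,\xi_R$ at $u_L,u_R$ and values $\xi_j^\pm(y)$ at the endpoints of $I_j$. We use the change of variables
\[
x^1=\phi(t,u,y):=g(y)+t\chi(t,u,y),\qquad \mu:=\p_u\phi=t\chi_u,\qquad \eta:=-\nabla_y\phi .
\]

\begin{definition}[\textbf{Configurations}]\label{D:CONF}
A \emph{configuration} is a pair $X=(U,\chi)$ on $[0,T]\times[u_L,u_R]\times\T^{d-1}$ that is smooth on each sector, up to its boundary and up to $t=0$, and has the following properties.
\begin{enumerate}
\item[(i)] At $t=0$, we have $\chi=\chi^0$ and $U=\bar U(\chi^0,y)$.
\item[(ii)] $\chi$ is continuous, is affine in $u$ on the gaps, and equals $\xi_L,\xi_R$ at $u_L,u_R$.
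\item[(iii)] $U$ is continuous across the sonic interfaces. It equals $U^-(t,\phi,y)$ at $u_L$ and $U^+(t,\phi,y)$ at $u_R$.
\end{enumerate}
\end{definition}

\subsection{The equations and their linearization}
Let $D:=t\p_t$, so that $\phi_t=\chi+D\chi$. Set $b_j:=\phi_t-\lambda_j(U,\eta)$. We define the \emph{residual} $\cE(X)=(\cR,\cB,\cH)$ by
\begin{align*}
\cR&:=DU+tM^a\p_aU-\chi_u^{-1}(\phi_t-M(U,\eta))\p_uU&&\text{in each sector},\\
\cB_j&:=b_j&&\text{on }I_j\text{, types R and N},\\
\cH_j&:=\phi_t[U]-[F^1+\eta_aF^a]&&\text{on }I_j\text{, type S}.
\end{align*}
By the chain rule, $\cR$ is $t$ times the left side of \eqref{E:SYS}. The equation $\cB_j=0$ is the eikonal equation, and $\cH_j=0$ is the Rankine--Hugoniot condition.

\begin{definition}[\textbf{Wave solutions}]
A \emph{wave solution} is a configuration with $\chi_u>0$ and $\cE(X)=0$.
\end{definition}

\begin{lemma}[\textbf{The linearized equations}]\label{L:LIN}
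For a variation $(\dot U,\psi)$ of $(U,\chi)$, define the good unknown $V:=\dot U-\psi\chi_u^{-1}\p_uU$. Then
\begin{align}
d\cR&=\cL V+\psi\chi_u^{-1}\p_u\cR,\label{E:DR}\\
d\cB_j&=D\psi+\psi+t(\p_{\eta_a}\lambda_j)\p_a\psi-d\lambda_j\cdot\dot U,\label{E:DB}\\
d\cH_j&=(D\psi+\psi)[U]+t\p_a\psi\,[F^a]+[(\phi_t-M)\dot U],\label{E:DH}
\end{align}
where
\[
\cL V:=DV+tM^a\p_aV-\chi_u^{-1}\sum_jb_j\Pi_j\p_uV+t\,dM^a[V]\p_aU+\chi_u^{-1}dM[V]\p_uU .
\]
\end{lemma}

\begin{proof}
Put $\vartheta=\psi/\chi_u$ and write $(\dot U,\psi)=(V,0)+\vartheta\,\p_u(U,\chi)$. The first summand contributes $\cL V$ to $d\cR$. The second is generated by the reparametrization $u\mapsto u+\epsilon\vartheta$. Since $\cR$ transforms as a scalar, it contributes $\vartheta\p_u\cR$. The other two identities follow by direct differentiation.
\end{proof}

Since $\ell_j(\phi_t-M)=b_j\ell_j$, we also have the identity
\begin{equation}\label{E:T}
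\cT_j:=\ell_j(DU+tM^a\p_aU)=\ell_j\cR+b_j\chi_u^{-1}\ell_j\p_uU .
\end{equation}
On an interface, $\cT_j$ depends only on the traces of $U$ and $\chi$ and on their tangential derivatives. We will use \eqref{E:T} to show that continuity of the $j$-th component at a sonic interface is propagated by the equations.

\section{Construction of an approximate solution}\label{S:APP}

\begin{proposition}[\textbf{A configuration with flat residual}]\label{P:APP}
Under (H1) and (H3), there is a configuration $X^{(0)}$ whose residual vanishes to infinite order at $t=0$.
\end{proposition}

\begin{proof}
We first construct its Taylor series in $t$.

\smallskip\noindent\textbf{Step 1: The gaps.} On the $i$-th gap, $0\le i\le m$, we take $U=W_i(t,t\chi,y)$. Here $W_i(t,x,y)$ is a formal power series in $t$ and $x=x^1-g(y)$, with coefficients that are smooth in $y$. It solves \eqref{E:SYS} formally and has constant term $U_i(y)$. Then $\cR=0$ on the gaps, whatever $\chi$ is.

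For $W_0$ and $W_m$, we take the Taylor series of $U^-$ and $U^+$. Each remaining $W_i$ is determined by its Cauchy data $W_i(0,x,y)$, whose coefficients of positive order are at our disposal. If we change the coefficient of $x^k$ by $\sum_jR_j\alpha_j(y)$, then $U$ changes by $t^kV+O(t^{k+1})$, where
\begin{equation}\label{E:GAP}
V=\sum_jR_j\alpha_j(\xi-\lambda_j)^k,\qquad \xi=\chi^0 .
\end{equation}
This function satisfies $\cL_kV=0$.

\smallskip\noindent\textbf{Step 2: The equations at order $k$.} Suppose that $\cE$ and the jumps of $U$ at the sonic interfaces are $O(t^k)$. At a wave of type N, we use the right trace to define $\cB_j$. By (H1), this supposition holds for $k=1$.

We add $t^k(\dot U,\psi)$ to $X$ in the fans, add $t^k\psi$ to $\chi$ at the other waves, and modify the inner gaps by \eqref{E:GAP}. Put $V=\dot U-\psi\bar U'$. By Lemma~\ref{L:LIN}, the coefficients of $t^k$ change as follows:
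\begin{equation}\label{E:ORDERK}
\begin{aligned}
\cR&:\ \cL_kV, &\qquad \cH_j&:\ (k+1)\psi[\bar U]-[(M-\xi)V],\\
\cB_j\ \text{(type R)}&:\ k\psi-d\lambda_j\cdot V, &\qquad \cB_j\ \text{(type N)}&:\ (k+1)\psi-d\lambda_j\cdot V,\\
[U]&:\ [V]+\psi[\bar U'].
\end{aligned}
\end{equation}

Consider $\cL_kV=f$ in the $j$-th fan, and write $V=\sum_iR_iv_i$. There $\ell_j(M-\xi)=0$ and $\ell_jdM[R_j]\bar U'=d\lambda_j\cdot\bar U'=1$. Hence the $j$-th component of the equation reads
\begin{equation}\label{E:ALG}
(k+1)v_j=\ell_jf-\sum_{i\ne j}\ell_j\,dM[R_iv_i]\,\bar U' .
\end{equation}
After we substitute this, the other components satisfy a regular system of ordinary differential equations. Thus, we can cancel the coefficient of $t^k$ in $\cR$, and $n-1$ free constants remain in each fan.

Next, we cancel the coefficient of $t^k$ in $\cH_j$ at each shock and in $(1-\Pi_j)[U]$ at each sonic interface. The latter condition does not involve $\psi$, since $[\bar U']$ lies in the range of $\Pi_j$.

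The unknowns are $n$ constants for each of the $m-1$ inner gaps, $n-1$ constants for each fan, and one constant for each shock. There are $2(n-1)$ conditions for each fan, $n$ for each shock, and $n-m_j$ for each wave of type N. For every type of wave, the conditions therefore exceed the wave's own unknowns by $n-m_j$. Since $\sum_j(n-m_j)=n(m-1)$, the linear system is square. It is injective by (H3), so it has a unique solution, which is smooth in $y$.

Finally, \eqref{E:ORDERK} determines $\psi$ on the waves of types R and N so that $\cB_j=O(t^{k+1})$. We interpolate $\psi$ affinely on the gaps. This changes $U$ there only by $O(t^{k+1})$.

\smallskip\noindent\textbf{Step 3: The remaining jump.} At a sonic interface of the $j$-th family, we now have $[U]=t^kR_j\alpha+O(t^{k+1})$ for some $\alpha(y)$. On a side that lies in a fan, $b_j=O(t^{k+1})$. On a side that lies in a gap, $b_j=O(t^k)$ and $\p_uU=O(t)$. By \eqref{E:T}, $\cT_j=O(t^{k+1})$ on both sides. On the other hand, $DU=O(t)$, and so the definition of $\cT_j$ gives $[\cT_j]=k\alpha t^k+O(t^{k+1})$. Hence $\alpha=0$, and the induction closes.

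\smallskip
Borel's lemma now provides smooth functions with these Taylor series. We define $\chi$ on the gaps by affine interpolation. The defects in Definition~\ref{D:CONF}(iii) are flat at $t=0$, and we remove them by adding affine functions of $u$ to $U$ on the gaps.
\end{proof}

\section{Norms and smoothing operators}\label{S:NORMS}

From now on, $T\le1$, $\sigma:=\log t$, and $\sigma_0:=\log T$, so that $D=\p_\sigma$. A derivative $\p^\alpha$ in $(\sigma,u,y)$ has \emph{weight} $\wt\alpha:=\alpha_\sigma+2\alpha_u+|\alpha_y|$. It is \emph{tangential} if $\alpha_u=0$.

\begin{definition}[\textbf{Norms and the space of corrections}]
For $\gamma\ge0$, we set
\[
\|f\|_{k,\gamma}:=\max_{\wt\alpha\le k}\ \sup_{\sigma\le\sigma_0}e^{-\gamma\sigma}|\p^\alpha f|,\qquad \|f\|_k:=\|f\|_{k,0}.
\]
The supremum is taken over each sector or interface on which $f$ is defined. We call $f$ \emph{flat} if all of these norms are finite. Equivalently, $f$ is smooth up to $t=0$ and vanishes there to infinite order. We denote by $\sX$ the vector space of flat $Y$ that satisfy the homogeneous versions of (ii) and (iii) in Definition~\ref{D:CONF}. Thus, $X^{(0)}+Y$ is a configuration for every $Y\in\sX$.
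\end{definition}

Implicit constants may depend on the data and on the indices $k,\gamma$ of the norms, unless we state otherwise. \emph{They never depend on $T$.}

We define a projection $\pi$ from flat, piecewise smooth pairs onto $\sX$ as follows. It does nothing in the fans. For the $\chi$-component, it keeps the right trace at the waves of types S and N, prescribes zero at $u_L$ and $u_R$, and interpolates affinely on the gaps. For the $U$-component, it adds on each gap the affine function of $u$ that produces the following endpoint values:
\begin{itemize}
\item the trace from the fan, at the edge of a fan;
\item the right trace, at a wave of type N;
\item the unchanged one-sided trace, at a shock;
\item zero, at $u_L$ and $u_R$.
\end{itemize}
The map $\pi$ is bounded in every norm $\|\cdot\|_{k,\gamma}$.

\begin{lemma}[\textbf{Calculus inequalities}]\label{L:CALC}
Let $k$ and $l$ be even.
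\begin{enumerate}
\item[(a)] If $\wt\alpha\le k$, then $\|\p^\alpha f\|_{0,\gamma}\lesssim\|f\|_{0,\gamma}^{1-\wt\alpha/k}\|f\|_{k,\gamma}^{\wt\alpha/k}$.
\item[(b)] We have $\|fh\|_{k,\gamma}\lesssim\|f\|_0\|h\|_{k,\gamma}+\|f\|_k\|h\|_{0,\gamma}$. If $G(t,u,y,f)$ is smooth and vanishes for $f=0$, then $\|G(f)\|_{k,\gamma}\lesssim\|f\|_{k,\gamma}$ for $f$ with values in a fixed compact set.
\item[(c)] Given $k_*$, there are operators $S_\theta:\sX\to\sX$, $\theta\ge1$, such that for all $\gamma$,
\[
\|S_\theta Y\|_{k+l,\gamma}\lesssim\theta^l\|Y\|_{k,\gamma},\qquad
\|Y-S_\theta Y\|_{l,\gamma}\lesssim\theta^{l-k}\|Y\|_{k,\gamma}\quad(l\le k\le k_*).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $f$ from each sector in $u$ and $\sigma$ by Seeley's reflection \cite{Se}. This acts in one variable at a time, so it is bounded in our norms. Let $K_\theta$ be convolution with a product of compactly supported kernels of integral one, at scale $\theta^{-2}$ in $u$ and $\theta^{-1}$ in $(\sigma,y)$. Choose the kernels so that their moments of orders $1,\dots,k_*$ vanish. Taylor's formula gives (c) for $K_\theta$, and we set $S_\theta=\pi K_\theta$.

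For (a), we may take $k_*\ge k>\wt\alpha$. We have $\|\p^\alpha K_\theta f\|_{0,\gamma}\lesssim\theta^{\wt\alpha}\|f\|_{0,\gamma}$ and $\|\p^\alpha(K_{2\theta}-K_\theta)f\|_{0,\gamma}\lesssim\theta^{\wt\alpha-k}\|f\|_{k,\gamma}$. We sum the second bound over dyadic scales and optimize in $\theta$.

Part (b) follows from (a) and the Leibniz and chain rules. For the second assertion, we argue on unit intervals in $\sigma$, where $e^{-\gamma\sigma}$ is comparable to a constant.
\end{proof}

The residual involves derivatives of weight at most two. Hence, for $X=X^{(0)}+Y$ with $T$, $\|Y\|_2$ and $\|Z\|_2$ small, and for even $k$,
\begin{gather}
\|\cE(X)\|_{k,\gamma}\lesssim1+\|Y\|_{k+2,\gamma},\qquad \|d\cE(X)Z\|_{0,\gamma}\lesssim\|Z\|_{2,\gamma},\label{E:N1}\\
\|\cE(X+Z)-\cE(X)-d\cE(X)Z\|_{0,\gamma}\lesssim\|Z\|_{2,\gamma}^2 .\label{E:N2}
\end{gather}

\section{Energy estimates for the linearized problem}\label{S:LIN}

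\subsection{Statement of the linear problem}
Let $X=X^{(0)}+Y$, with $Y\in\sX$. This configuration need not satisfy the eikonal equations, so we modify $\cL$ slightly.

For a wave of type R or N, let $\mathrm{pr}_j$ be the nearest point projection onto $I_j$. Let $\kappa_j(u)$ be a cutoff that equals one near $I_j$ and vanishes near the other waves and near $u_L,u_R$. Set
\[
\tilde b_j:=b_j-\kappa_j\,\cB_j\circ\mathrm{pr}_j,\qquad \omega_j(u):=u-\mathrm{pr}_j(u).
\]
For a shock, set $\tilde b_j:=b_j$, and let $\omega_j$ be $-1$ to the left of $I_j$ and $+1$ to its right. Let $\tilde\cL$ be the operator $\cL$ with each $b_j$ replaced by $\tilde b_j$.

We solve the following problem for $V$ in the sectors and $\psi$ on $\bigcup_jI_j$:
\begin{equation}\label{E:LP}
\begin{aligned}
\tilde\cL V&=f&&\text{in each sector},\\
(1-\Pi_j)[V]&=0&&\text{at the sonic interfaces of family }j,\\
V&=0&&\text{at }u_L\text{ and }u_R,\\
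d\cH_j&=G_j&&\text{at the shocks},\\
d\cB_j&=e_j&&\text{on }I_j\text{, types R and N}.
\end{aligned}
\end{equation}
Here $d\cH_j$ and $d\cB_j$ are given by \eqref{E:DH} and \eqref{E:DB}, with $\dot U=V+\psi\chi_u^{-1}\p_uU$. For type N, we use right traces.

\begin{proposition}[\textbf{Tame solvability}]\label{P:LIN}
There are an even integer $r_1$, constants $\delta,T_0>0$, and an increasing sequence $\gamma_k$ with the following property. If $T\le T_0$ and $\|Y\|_{r_1}\le\delta$, then for all flat data $\mathbf f=(f,G,e)$, the problem \eqref{E:LP} has a unique flat solution. For even $k$ and $\gamma\ge\gamma_k$, it satisfies
\begin{equation}\label{E:TAME}
\|(V,\psi)\|_{k,\gamma}\lesssim\|\mathbf f\|_{k+r_1,\gamma}+\|Y\|_{k+r_1}\|\mathbf f\|_{r_1,\gamma}.
\end{equation}
\end{proposition}

The proof occupies the rest of this section. The first four lines of \eqref{E:LP} form a closed problem, which we treat first.

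\subsection{Reduction to a fixed transversal matrix}
By \eqref{E:SIGN}, if $T_0$ and $\delta$ are small, then on each sector
\[
\tilde b_j=\omega_j\beta_j,\qquad \beta_j\text{ smooth},\qquad \beta_j\approx1 .
\]
In the $j$-th fan, both $\tilde b_j$ and $\omega_j$ vanish, and we set $\beta_j=1$. At the end of a gap where $\omega_j=0$, the function $\tilde b_j$ has a simple zero, and the division costs one $u$-derivative. At a sonic interface of the $j$-th family, the $\beta_i$ with $i\ne j$ are continuous.

Let $\Lambda=\mathrm{diag}(\beta_j^{-1/2}I_{m_j})$. Substitute $V=R\Lambda v$, and multiply the equation by $\chi_u\Lambda R^\top A$. Keeping the name $f$ for the new source, we obtain
\begin{equation}\label{E:NORMAL}
P^0\p_\sigma v+\tau P^a\p_av-\Omega(u)\p_uv+Pv=f,\qquad \Omega:=\mathrm{diag}(\omega_jI_{m_j}).
\end{equation}
Here $\tau=t$, the matrix $P^0=\chi_u\Lambda^2$ is diagonal and positive, and the $P^a$ are symmetric.

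The matrix $\Omega$ is Lipschitz across the sonic interfaces. The second line of \eqref{E:LP} says that $\Omega v$ is continuous there. Equivalently, \eqref{E:NORMAL} holds across these interfaces in the sense of distributions. The shock conditions take the form
\begin{equation}\label{E:BC}
h^0\p_\sigma\psi+\tau h^a\p_a\psi+h\psi+[Nv]=G .
\end{equation}

We extend the problem to $\sigma\in\R$. To do so, we extend $Y$ and the data by Seeley's reflection, with support in $\sigma\le\sigma_0+1$. We then compose all coefficients, including $\tau$, with a smooth nondecreasing function of $\sigma$ that is the identity for $\sigma\le\sigma_0$ and is eventually constant and at most $\sigma_0+1$. Note that $|\p_\sigma^l\tau|\lesssim\tau$ for all $l$.

\subsection{The basic $L^2$ estimate}
In the rest of this section, $\|\cdot\|$ and $|\cdot|$ denote the $L^2$ norms with weight $e^{-\gamma\sigma}$ in the sectors and on the shocks, respectively. Set
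\[
\cN(v,\psi)^2:=\gamma\|v\|^2+|v|^2+\gamma^2|\psi|^2+|\p_\sigma\psi|^2+|\tau\nabla_y\psi|^2 .
\]
We will prove that, with $C$ independent of $\gamma$,
\begin{equation}\label{E:L2}
\cN(v,\psi)^2\le C\big(\gamma^{-1}\|f\|^2+|G|^2\big).
\end{equation}
We use the following result of Majda \cite{Ma1}, in the form for Lipschitz coefficients given in \cite[\S\S2--3]{Me4}; see also \cite[Ch.~12]{BS}. The block structure condition required there follows from constant multiplicity \cite{Me3}.

\begin{theorem}[\textbf{The linear problem for one shock}]\label{T:MM}
On $\R^{1+d}$, consider a first-order system in $\pm u>0$ with a jump condition of the form \eqref{E:BC} on $u=0$, with $\tau=1$ and no lower-order terms. Suppose that the coefficients are smooth functions of a Lipschitz map into a compact set of parameters. Suppose that for each value of the parameters, the frozen system is symmetric hyperbolic with constant multiplicities, $\{u=0\}$ is noncharacteristic, and the uniform Kreiss--Lopatinski condition holds. Then there are $\gamma_0$ and $C$, depending only on the compact set and the Lipschitz bound, such that for $\gamma\ge\gamma_0$ and $f,G\in e^{\gamma\sigma}L^2$, there is a unique solution with $\cN<\infty$. It satisfies \eqref{E:L2}.
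\end{theorem}

\begin{lemma}[\textbf{$L^2$ well-posedness}]\label{L:L2}
For large $\gamma$, the problem \eqref{E:NORMAL}--\eqref{E:BC}, with the conditions at the sonic interfaces and at $u_L,u_R$, has a unique solution with $\cN<\infty$. It satisfies \eqref{E:L2}. For data that belong to all of the weighted spaces, the solution is independent of $\gamma$. It vanishes for $\sigma<\sigma_1$ if the data do.
\end{lemma}

\begin{proof}
Cover the domain by boxes $\mathcal Q_\nu$ with bounded overlap. Each box has unit length in $\sigma$, a small fixed length in $u$, and length comparable to $\tau_\nu$ in $y$, where $\tau_\nu$ is the value of $\tau$ at its center. Choose a subordinate partition of unity $\rho_\nu$, and cutoffs $\tilde\rho_\nu$ supported in $\mathcal Q_\nu$ with $\tilde\rho_\nu\rho_\nu=\rho_\nu$. We can arrange that their derivatives with respect to $\p_\sigma$, $\p_u$ and $\tau\p_a$ are uniformly bounded.

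In $\mathcal Q_\nu$, rescale $y$ by $\tau_\nu$ and drop the terms of order zero. Extend the coefficients by composing them with the nearest point projection onto the box. This produces a model problem of one of two kinds.

If the box meets a shock, then $\tilde\cL=\cL$ in it. Up to a change of frame and a rescaling of $u$ and $y$ by factors comparable to one, the frozen problems are close to the linearized planar shocks of (H2). Uniform stability is an open condition. Hence Theorem~\ref{T:MM} applies, uniformly in $\nu$.

If the box meets no shock, then the model is a symmetric system in which $\Omega(u)$ is Lipschitz, while $P^0$ and $P^a$ are bounded and are Lipschitz in $(\sigma,y)$. At $u_L$ we have $\Omega<0$, and at $u_R$ we have $\Omega>0$, so $v=0$ is the inflow condition. Multiplication by $e^{-2\gamma\sigma}v$ gives $\gamma\|v\|\le C\|f\|$. The same estimate for the adjoint gives existence. Friedrichs' lemma, applied first in $(\sigma,y)$ and then in $u$, shows that every $L^2$ solution obeys the estimate.

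Let $(v_\nu,\psi_\nu)$ solve the model problem with data $\rho_\nu(f,G)$. Then $\sum_\nu\tilde\rho_\nu(v_\nu,\psi_\nu)$ solves the full problem up to errors. These are bounded pointwise by $C\sum_\nu\mathbf 1_{\mathcal Q_\nu}|v_\nu|$ in the interior and by $C\sum_\nu\mathbf 1_{\mathcal Q_\nu}|\psi_\nu|$ on the shocks. In the norm on the right of \eqref{E:L2}, the errors are at most $C\gamma^{-1}$ times the data. A Neumann series gives existence. Applying the model estimates to $\rho_\nu(v,\psi)$ and absorbing the same errors gives \eqref{E:L2} and uniqueness.

Next, let $|\gamma'-\gamma|\le1$, and multiply the difference of the two corresponding solutions by $(1+e^{(\gamma'-\gamma)\sigma})^{-1}$. The product belongs to the space with weight $\gamma$. It solves a homogeneous problem that differs from ours by bounded terms of order zero, so it vanishes. Thus, the solution does not depend on $\gamma$. The last assertion follows by letting $\gamma\to\infty$ in \eqref{E:L2}.
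\end{proof}

\subsection{Higher-order estimates}
Let $A_i\ge1$ bound the derivatives of weight at most $i+1$ of the coefficients $P^0,P^a,P,h^0,h^a,h,N$. Let $F_l$ be the sum of the weighted $L^2$ norms of the derivatives of $f$ and $G$ of weight at most $l$. Set
\[
N_l:=\sum_{\wt\alpha\le l}\|\p^\alpha v\|+\gamma^{-1/2}\sum_{\wt\alpha\le l,\ \alpha_u=0}\cN(\p^\alpha v,\p^\alpha\psi),
\qquad E_l:=F_l+\sum_{i=1}^lA_iN_{l-i}.
\]
Below, $C_l$ is independent of $\gamma$, whereas $C$ may depend on $l$ and $\gamma$. We claim that for $\gamma$ large in terms of $l$,
\begin{equation}\label{E:IND}
N_l\le CE_l .
\end{equation}

\smallskip\noindent\textbf{Tangential derivatives.} Let $\p^\alpha$ be tangential, with $\wt\alpha\le l$. It commutes with $\Omega(u)\p_u$ and preserves the conditions at the sonic interfaces and at $u_L,u_R$. Its commutator with \eqref{E:NORMAL} has norm at most $C_lN_l+CE_l$. Its commutator with \eqref{E:BC} involves only $v$, $\psi$, $\p_\sigma\psi$ and $\tau\nabla_y\psi$, differentiated at most $l-1$ times, so it has norm at most $CE_l$. By \eqref{E:L2},
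\begin{equation}\label{E:TAN}
\gamma^{-1/2}\cN(\p^\alpha v,\p^\alpha\psi)\le C_l\gamma^{-1}N_l+CE_l .
\end{equation}

\smallskip\noindent\textbf{Transversal derivatives of noncharacteristic components.} Let $v_i$ be the block of $v$ that belongs to the $i$-th family. On a set where $|\omega_i|\ge c>0$, we solve \eqref{E:NORMAL} for $\p_uv_i$ and differentiate the result. This exchanges a derivative of weight two for one of weight one. Hence, on such a set,
\begin{equation}\label{E:NONCHAR}
\|\p^\alpha v_i\|\le C_lN_l+CE_l\qquad\text{if }\alpha_u\ge1\text{ and }\wt\alpha\le l+1 .
\end{equation}
If $\wt\alpha\le l$, we use this with $l-1$ in place of $l$ and obtain the bound $CE_l$.

\smallskip\noindent\textbf{Transversal derivatives of characteristic components.} It remains to estimate $\kappa_jv_j$ for the waves of types R and N. On each sector, this function solves a symmetric system with principal part
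\[
P^0_{jj}\p_\sigma+\tau P^a_{jj}\p_a-\omega_j\p_u .
\]
At each end of the sector, either $\omega_j$ vanishes or $\kappa_j$ vanishes identically nearby. The energy identity therefore has no boundary term.

Apply $\p^\alpha$, with $\alpha_u\ge1$ and $\wt\alpha\le l$. The only terms of weight $l+1$ on the right are $\kappa_j\tau P^a_{ji}\p_a\p^\alpha v_i$ with $i\ne j$. Since $\omega_i\ne0$ on the support of $\kappa_j$, these are controlled by \eqref{E:NONCHAR}. All other terms have norm at most $C_lN_l+CE_l$. The energy estimate gives
\begin{equation}\label{E:CHAR}
\|\p^\alpha(\kappa_jv_j)\|\le C_l\gamma^{-1}N_l+CE_l .
\end{equation}
Summing \eqref{E:TAN}--\eqref{E:CHAR} and taking $\gamma$ large, we obtain \eqref{E:IND}.

\smallskip\noindent\textbf{Justification of the differentiations.} For the tangential estimate, we first apply the argument to $(1-\epsilon\Delta)^{-1}(v,\psi)$, where $\Delta$ is the Laplacian in $(\sigma,y)$. This regularization commutes with $\Omega\p_u$. Its commutator with a tangential operator $P\p$ is
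\[
(1-\epsilon\Delta)^{-1}\,\epsilon[\Delta,P]\p\,(1-\epsilon\Delta)^{-1}.
\]
Since $\epsilon(1-\epsilon\Delta)^{-1}\nabla$ is uniformly bounded from $L^2$ to $H^1$, the commutator obeys the bounds used above. We let $\epsilon\to0$ and repeat the argument for the differentiated system.

For transversal derivatives, we use induction on $\alpha_u$. The equation gives one more derivative of the noncharacteristic components. Then $\kappa_jv_j$ is as regular as its source. Indeed, we can extend the coefficients and the source of its equation across the ends of the sector and solve on the whole line. The restriction of that solution is $\kappa_jv_j$, because the energy identity has no boundary term.

\subsection{End of the proof of Proposition~\ref{P:LIN}}
The coefficients are obtained from finitely many derivatives of $X$ by smooth functions, traces, and the division by $\omega_j$. By Lemma~\ref{L:CALC}, there is a fixed even $r_0$ such that, if $\|Y\|_{r_0}\le\delta$ and $k$ is even,
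\[
A_i\lesssim H^{i/k}\quad(i\le k),\qquad H:=1+\|Y\|_{k+r_0}.
\]
Induction in \eqref{E:IND} then gives
\begin{equation}\label{E:NK}
N_k\lesssim\sum_{l\le k}H^{(k-l)/k}F_l .
\end{equation}

To pass to supremum norms, fix $\sigma_1\le\sigma_0$. By the last assertion of Lemma~\ref{L:L2}, we may replace the data by the Seeley extension of their restriction to $\sigma\le\sigma_1$, supported in $\sigma\le\sigma_1+1$. We apply \eqref{E:NK} with the weight $\gamma-1$. Then $F_l\lesssim e^{\sigma_1}\|\mathbf f\|_{l,\gamma}$. Lemma~\ref{L:CALC}(a) and Young's inequality give
\[
N_k\lesssim e^{\sigma_1}\big(\|\mathbf f\|_{k,\gamma}+H\|\mathbf f\|_{0,\gamma}\big).
\]
Sobolev embedding on $\sigma_1-1\le\sigma\le\sigma_1$ costs a fixed number of derivatives and restores the weight $e^{-\gamma\sigma_1}$. The changes of frame are controlled by Lemma~\ref{L:CALC}(b). This proves \eqref{E:TAME} for $V$, and for $\psi$ at the shocks.

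The last line of \eqref{E:LP} is a scalar transport equation in $(\sigma,y)$ for $\psi$, in which $u$ is a parameter and $V$ is now known. The same energy argument, with no boundary terms, gives \eqref{E:TAME} for its solution after we increase $r_1$.

The solution is flat, since $k$ and $\gamma$ can be taken arbitrarily large. To prove uniqueness, we extend a flat solution past $\sigma_0$ and apply Lemma~\ref{L:L2}, followed by the energy estimate for the transport equations. \qed

\begin{remark}[\textbf{Systems on an interface}]\label{R:INT}
The argument just used for $\psi$ gives \eqref{E:TAME} for flat solutions of any symmetric system $\p_\sigma\alpha+t\,c^a\p_a\alpha+c\,\alpha=f$ on an interface, whose coefficients depend smoothly on boundedly many derivatives of $X$.
\end{remark}

\section{The Newton correction}\label{S:NEWTON}

The solution of \eqref{E:LP} does not directly give an element of $\sX$, because $\dot U$ may jump at the sonic interfaces. We now show that this jump is quadratically small.

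\begin{proposition}[\textbf{An approximate Newton step}]\label{P:NEWTON}
There is an even $r\ge r_1+2$ with the following property. Let $T\le T_0$, $Y\in\sX$, and $\|Y\|_r\le\delta$. Put $X=X^{(0)}+Y$ and $\cE=\cE(X)$. Then there is a $Z\in\sX$ such that
\begin{align}
\|Z\|_{k,\gamma}&\lesssim\|\cE\|_{k+r,\gamma}+\|Y\|_{k+r}\|\cE\|_{r,\gamma}&&(k\text{ even},\ \gamma\ge\gamma_k),\label{E:Z1}\\
\|\cE+d\cE(X)Z\|_{0,\gamma}&\lesssim\|\cE\|_{r,\gamma}^2&&(\gamma\ge\gamma_r).\label{E:Z2}
\end{align}
\end{proposition}

\begin{proof}
Solve \eqref{E:LP} with $(f,G,e)=-(\cR,\cH,\cB)$. Extend $\psi$ affinely to the gaps, with $\psi=0$ at $u_L$ and $u_R$. Set
\[
\dot U:=V+\psi\chi_u^{-1}\p_uU,\qquad Z^\sharp:=(\dot U,\psi),\qquad Z:=\pi Z^\sharp .
\]
Then \eqref{E:Z1} follows from \eqref{E:TAME} and Lemma~\ref{L:CALC}(b).

Let $Q$ denote any sum of products of a derivative of $\cE$, a derivative of $(V,\psi)$, and a coefficient that depends on $X$. In each instance below, the number of derivatives is bounded independently of $r$. If $r$ is large enough, then \eqref{E:TAME} gives
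\[
\|Q\|_{r_1+2,\gamma}\lesssim\|\cE\|_{r,\gamma}^2 .
\]
The coefficients of $\cL-\tilde\cL$ are linear in $\cB$. Therefore, \eqref{E:DR} and \eqref{E:LP} show that in the direction $Z^\sharp$,
\begin{equation}\label{E:RAW}
d\cR=-\cR+Q,\qquad d\cB=-\cB,\qquad d\cH=-\cH .
\end{equation}
The difference $Z-Z^\sharp$ consists of affine lifts of the jumps $J:=[\dot U]$ at the sonic interfaces. By \eqref{E:N1}, it suffices to prove that $\|J\|_{2,\gamma}\lesssim\|\cE\|_{r,\gamma}^2$.

Fix a sonic interface of the $j$-th family. Since $U$ and $\chi$ are continuous there,
\[
[\cR]=-(\phi_t-M)[\chi_u^{-1}\p_uU].
\]
The matrix $\phi_t-M$ is invertible on the range of $1-\Pi_j$. Together with the second line of \eqref{E:LP}, this gives
\[
(1-\Pi_j)J=\psi(1-\Pi_j)[\chi_u^{-1}\p_uU]=Q .
\]
Thus, $J=R_j\alpha+Q$ with $\alpha:=\ell_jJ$.

To estimate $\alpha$, we linearize both expressions for $\cT_j$ in \eqref{E:T}, on each side of the interface. We write $O(J)$ for terms that are linear in $J$ and contain no derivatives of $J$.

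On the side where we solved the transport equation, $db_j=-b_j$. On the other side, $db_j=-b_j+O(J)$, by \eqref{E:DB}. The last expression in \eqref{E:T} and \eqref{E:RAW} therefore give $d\cT_j=-\cT_j+O(J)+Q$ on both sides. Since $[\cT_j]=0$, we find that $[d\cT_j]=O(J)+Q$.

On the other hand, $\psi$ is continuous, and so the definition of $\cT_j$ gives
\[
[d\cT_j]=\ell_j(DJ+tM^a\p_aJ)+O(J).
\]
Comparing the two formulas and substituting $J=R_j\alpha+Q$, we obtain
\[
\p_\sigma\alpha+t\,(R_j^\top AM^aR_j)\p_a\alpha+c\,\alpha=Q
\]
for a matrix $c$ that depends on $X$. This system is symmetric, and $\alpha$ is flat. Remark~\ref{R:INT} gives $\|\alpha\|_{2,\gamma}\lesssim\|\cE\|_{r,\gamma}^2$, as required.
\end{proof}

\section{The main theorem}\label{S:MAIN}

\subsection{Statement and proof}

\begin{theorem}[\textbf{Solution of the multidimensional Riemann problem}]\label{T:MAIN}
Assume (H1)--(H3). There is a $T>0$ for which the following conclusions hold.

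\smallskip\noindent\underline{\textbf{Existence and uniqueness.}} There is a wave solution $X=(U,\chi)$ on $[0,T]$. Every wave solution on $[0,T']$, $T'\le T$, is a restriction of $X$.

\smallskip\noindent\underline{\textbf{Behavior in Cartesian coordinates.}} Transfer $U$ to the wedge $\xi_Lt\le x^1-g(y)\le\xi_Rt$ by means of $x^1=\phi(t,u,y)$, and extend it by $U^\pm$ outside. The resulting function is bounded, attains the data in $L^1_{\mathrm{loc}}$, and solves \eqref{E:SYS} classically away from the fronts. Moreover:
\begin{itemize}
\item A wave of type S gives a smooth front that satisfies the Rankine--Hugoniot condition and the Lax inequalities.
\item A wave of type R gives a fan of width comparable to $t$, foliated by characteristic hypersurfaces that issue from $\Gamma$.
\item A wave of type N gives a smooth characteristic front that issues from $\Gamma$.
\item $U$ is continuous for $t>0$, except at the shocks. If the system is conservative, then $U$ is a weak solution.
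\item We have $U(t,g(y)+t\xi,y)\to\bar U(\xi,y)$ as $t\downarrow0$, whenever $\xi$ is not a shock speed.
\end{itemize}
\end{theorem}

\begin{proof}
The assertions in Cartesian coordinates follow from the definition of a wave solution, for small $T$. It remains to prove existence and uniqueness.

\smallskip\noindent\textbf{Step 1: The iteration.} Put $p=2r+6$. Fix an even $k\ge24r(1+p)$, take $\gamma=\gamma_k$, and use the smoothing operators of Lemma~\ref{L:CALC} with $k_*=k$. Let $\theta_{n+1}=\theta_n^{3/2}$, and define
\[
Y_0=0,\qquad Y_{n+1}=Y_n+S_{\theta_n}Z_n,
\]
where $Z_n$ is the correction of Proposition~\ref{P:NEWTON} at $Y_n$. Write $\cE_n=\cE(X^{(0)}+Y_n)$ and $H_n=1+\|Y_n\|_{k+r+2,\gamma}$. We claim that if $\theta_0$ is large and then $T$ is small, we have for all $n$
\begin{equation}\label{E:BOOT}
\|\cE_n\|_{0,\gamma}\le\theta_n^{-1},\qquad H_n\le\theta_n^p,\qquad \|Y_n\|_{2r,\gamma}\le\delta .
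\end{equation}
For $n=0$, this follows from Proposition~\ref{P:APP}.

Suppose that \eqref{E:BOOT} holds up to the index $n$. By \eqref{E:N1} and \eqref{E:Z1}, both $\|\cE_n\|_{k,\gamma}$ and $\|Z_n\|_{k,\gamma}$ are at most $CH_n$. Hence
\[
H_{n+1}\le C\theta_n^{r+2+p}\le\theta_{n+1}^p .
\]
By \eqref{E:Z1} at order zero and interpolation,
\[
\|Z_n\|_{0,\gamma}\lesssim\|\cE_n\|_{r,\gamma}\lesssim\theta_n^{-1+r(1+p)/k}.
\]
A second interpolation gives
\begin{equation}\label{E:LOW}
\|Z_n\|_{2r,\gamma}\lesssim\theta_n^{-1+3r(1+p)/k}\le\theta_n^{-7/8}.
\end{equation}
Summing \eqref{E:LOW} over the previous steps, we get $\|Y_{n+1}\|_{2r,\gamma}\le C\theta_0^{-7/8}\le\delta$. Finally, by \eqref{E:N1}, \eqref{E:N2} and \eqref{E:Z2},
\[
\|\cE_{n+1}\|_{0,\gamma}\lesssim\|\cE_n\|_{r,\gamma}^2+\|S_{\theta_n}Z_n\|_{2,\gamma}^2+\|Z_n-S_{\theta_n}Z_n\|_{2,\gamma}\lesssim\theta_n^{-7/4}+\theta_n^{2-k+p}.
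\]
For large $\theta_0$, this gives $\|\cE_{n+1}\|_{0,\gamma}\le\theta_{n+1}^{-1}$, and \eqref{E:BOOT} follows.

\smallskip\noindent\textbf{Step 2: Convergence in all norms.} For even $l$ and $\gamma'\ge\gamma_l$, put $H_n(l,\gamma')=1+\|Y_n\|_{l+r+2,\gamma'}$. By \eqref{E:N1} and \eqref{E:Z1},
\[
H_{n+1}(l,\gamma')\le C\theta_n^{r+2}\Big(H_n(l,\gamma')+\|Y_n\|_{l+r}\,H_n(0,\gamma')\Big),
\]
where $C$ depends on $l$ and $\gamma'$ but not on $n$.

For $l=0$, the factor $\|Y_n\|_r$ is bounded, and so $H_n(0,\gamma')\lesssim\theta_n^p$. For general $l$, it follows that $H_{n+1}(l,\gamma')\le C\theta_n^{r+2+p}H_n(l,\gamma')$. Hence $H_n(l,\gamma')\lesssim\theta_n^{p'}$ with $p'=2(r+3+p)$. This exponent is independent of $l$ and $\gamma'$.

Thus, the increments $Y_{n+1}-Y_n$ are $O(\theta_n^{3p'/2})$ in \emph{every} norm, while they are $O(\theta_n^{-7/8})$ in $\|\cdot\|_0$. We interpolate in the weight by H\"older's inequality, and in the number of derivatives by Lemma~\ref{L:CALC}(a). It follows that the increments are summable in every norm. The limit $Y$ belongs to $\sX$, and $X=X^{(0)}+Y$ is a wave solution.

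\smallskip\noindent\textbf{Step 3: Uniqueness.} Let $X'$ be another wave solution, and put $W=X'-X$. Suppose that the first nonzero term in the Taylor series of $W$ is $t^k(\dot U,\psi)$, where necessarily $k\ge1$. By the computation \eqref{E:ORDERK}, $V=\dot U-\psi\bar U'$ and the values of $\psi$ at the shocks solve \eqref{E:RES}. Here $V$ vanishes on the outer gaps because it vanishes at $u_L$ and $u_R$. By (H3), $V=0$, and $\psi=0$ at the shocks. The equations for $\cB_j$ in \eqref{E:ORDERK} and Definition~\ref{D:CONF}(ii) then give $\psi\equiv0$, and hence $\dot U=0$. This contradiction shows that $W$ is flat, so $W\in\sX$.

Since $\cE(X)=0$, we have $\tilde\cL=\cL$, and $(1-\Pi_j)[\chi_u^{-1}\p_uU]=0$ at the sonic interfaces. Therefore, the good unknown of $W$ solves \eqref{E:LP}, with data $d\cE(X)W$. These data are quadratic in $W$, because $\cE(X+W)=0$. We apply \eqref{E:TAME} with the norms taken over $\sigma\le\sigma_2$. As long as $\|W\|_r$ is small there, we obtain
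\[
\|W\|_{0,\gamma}\lesssim\|W\|_{r,\gamma}^2\lesssim\|W\|_{0,\gamma}^{3/2}\|W\|_{4r,\gamma}^{1/2},
\]
with constants independent of $\sigma_2$.

If $W\not\equiv0$, let $\sigma_1\ge-\infty$ be the infimum of $\sigma$ on its support. All norms of $W$ over $\sigma\le\sigma_2$ tend to zero as $\sigma_2\downarrow\sigma_1$. The last inequality then forces $W=0$ on $\sigma\le\sigma_2$ for some $\sigma_2>\sigma_1$, which is a contradiction.
\end{proof}

\subsection{Applications}\label{SS:EX}

\begin{proposition}[\textbf{Weak waves are nonresonant}]\label{P:WEAK}
Fix $(U_*,\eta_*)$, and suppose that the families of types R and S are genuinely nonlinear there. If $(\bar U,\eta)$ stays sufficiently close to $(U_*,\eta_*)$, then (H3) holds.
\end{proposition}

\begin{proof}
Let $\epsilon$ be the total strength of the waves. The fans have total width $O(\epsilon)$, and $\bar U'=O(1)$ in them. All constants in this proof are independent of $k$ and $\epsilon$. For a solution of \eqref{E:RES}, write
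\[
V=\sum_iR_iv_i,\qquad q_i:=(\lambda_i-\xi)v_i,\qquad \bar q:=\max_i\sup_\xi|q_i| .
\]
In the $j$-th fan, $q_j=0$, and $|V|\lesssim\bar q$ by \eqref{E:ALG}. Away from the $i$-th wave, the equation gives
\[
q_i'=-\frac{k+1}{\lambda_i-\xi}\,q_i+O(\bar q)\,\mathbf 1_{\mathrm{fans}} .
\]

The function $q_i$ is continuous at the sonic interfaces of the other families. At a shock of a family $j\ne i$ with strength $\epsilon_j$, the last line of \eqref{E:RES} gives $(k+1)|\psi_j|\epsilon_j\lesssim\bar q$. Since $\ell_i[\bar U]=O(\epsilon_j^2)$ and $[R]=O(\epsilon_j)$, the same line gives $|[q_i]|\lesssim\epsilon_j\bar q$.

Now integrate toward the $i$-th wave from the far left and from the far right, where $q_i=0$. By \eqref{E:SIGN}, the term with $k+1$ decreases $|q_i|$ in both cases. Hence $\bar q\le C\epsilon\bar q$, and so $\bar q=0$ for small $\epsilon$. It follows that $V=0$ and $\psi_j=0$.
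\end{proof}

Combining this with Lax's construction of the pointwise Riemann solutions, we obtain the following.

\begin{corollary}[\textbf{A multidimensional version of Lax's theorem}]
Consider a symmetrizable system of conservation laws whose speeds are simple and genuinely nonlinear at $(U_*,\eta_*)$. Suppose that the traces of the data on $\Gamma$ are close to $U_*$, that $-\nabla g$ is close to $\eta_*$, and that none of Lax's wave strengths vanishes anywhere on $\Gamma$. If the shocks that occur satisfy (H2), then the conclusions of Theorem~\ref{T:MAIN} hold. In particular, they hold with no further assumption on the open set of such data for which all waves are rarefactions.
\end{corollary}

\begin{remark}[\textbf{Elasticity and magnetohydrodynamics}]
Proposition~\ref{P:WEAK} also allows multiple speeds of type N. Consider hyperelasticity in material coordinates, near a state where the stored energy has a positive definite Hessian and the $2d$ nonzero speeds are simple and genuinely nonlinear. For a continuous deformation, the zero speed has type N. Hence, among such data, the theorem covers the open set that produces $2d$ weak rarefactions. It also applies to the symmetric form of ideal magnetohydrodynamics for a polytropic gas, near states where the normal and tangential magnetic fields are nonzero. There it covers simultaneous weak fast and slow rarefactions in both directions, with the remaining families of type N.
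\end{remark}

\begin{corollary}[\textbf{The isentropic Euler equations with large jumps}]
Consider the isentropic Euler equations in any dimension $d\ge2$, with a pressure law that satisfies $p'>0$ and $p''\ge0$. Suppose that the velocity tangent to $\Gamma$ is continuous across $\Gamma$, and that the normal Riemann problems do not produce vacuum. Suppose also that each of the two acoustic waves has the same type at all points of $\Gamma$. Then the conclusions of Theorem~\ref{T:MAIN} hold, with no restriction on the size of the jump.
\end{corollary}

\begin{proof}
Let $v_n$ be the normal velocity and $c$ the sound speed. After normalizing the conormal, the speeds are $\lambda_1=v_n-c$, $\lambda_2=v_n$ and $\lambda_3=v_n+c$. The tangential velocity is constant across the acoustic waves, so the middle wave has type N. Thus, (H1) is the classical solution of the Riemann problem.

The multiplicities are constant. By Majda's criterion \cite{Ma1,Ma3}, a compressive shock from density $\rho_0$ to $\rho_1$ is uniformly stable if $\mathsf M^2(\rho_1/\rho_0-1)<1$, where $\mathsf M$ is the Mach number of the flow behind the shock relative to it. The jump conditions and the convexity of $p$ give $\mathsf M^2\rho_1/\rho_0=[p]/(c_1^2[\rho])\le1$. Hence (H2) holds.

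It remains to check (H3). The perturbation of the tangential velocity solves a homogeneous transport equation and is continuous across the acoustic waves. It therefore vanishes.

Let $\dot z$ and $\dot w$ be the perturbations of the Riemann invariants $z=v_n-\int c/\rho$ and $w=v_n+\int c/\rho$. They are continuous across the middle wave. On $[\xi_1^+,\xi_3^-]$,
\[
\dot z=\alpha(\xi-\lambda_1)^k,\qquad \dot w=\beta(\lambda_3-\xi)^k .
\]

We claim that $|\dot w|\le|\dot z|$ at $\xi_1^+$. If the first wave has type R or N, then $w$ is constant across it. So $\dot w$ solves a regular homogeneous equation there and vanishes at $\xi_1^+$. In the case of a fan, \eqref{E:ALG} also shows that $V=0$ inside it. If the first wave is a shock, then the last line of \eqref{E:RES} says that $V$ is tangent to the Hugoniot curve
\[
v_n=v_{n,0}-h(\rho),\qquad h(\rho)^2=(p(\rho)-p(\rho_0))(\rho_0^{-1}-\rho^{-1}),\qquad\rho>\rho_0 .
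\]
Since $h'>0$, the claim follows from $\dot w=(c/\rho-h')\dot\rho$ and $\dot z=-(c/\rho+h')\dot\rho$.

By symmetry, $|\dot z|\le|\dot w|$ at $\xi_3^-$. On $[\xi_1^+,\xi_3^-]$, the function $|\dot z|$ increases and $|\dot w|$ decreases, each of them strictly unless it vanishes identically. Therefore,
\[
|\dot w(\xi_3^-)|\le|\dot w(\xi_1^+)|\le|\dot z(\xi_1^+)|\le|\dot z(\xi_3^-)|\le|\dot w(\xi_3^-)| .
\]
Equality holds throughout, which forces $\alpha=\beta=0$. Hence $V=0$ and $\psi_j=0$.
\end{proof}

\end{document}
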